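# The ends of four-dimensional Ricci shrinkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete four-dimensional gradient shrinking Ricci soliton has strictly subquadratic curvature growth, and hence finite topological type. No curvature assumption is made. Each end is asymptotic to $S^3/\Gamma\times\mathbb R$, or is modeled on $S^2\times\mathbb R^2$ in every direction, or has quadratic curvature decay away from finitely many rays. The results also hold for the orbifold shrinkers that arise as tangent flows of four-dimensional Ricci flows. In particular, these have only finitely many orbifold points.

## 1. Introduction

Singularities of the Ricci flow $\partial_tg=-2\mathrm{Ric}$ are modeled on shrinking solitons [P, B3]. In dimension four, Fang and Li [FL2] proved that the singular set of a noncollapsed limit flow is rectifiable. Outside a countable stratum $\mathcal S^0$, every singular point has a tangent flow that is a flat cone or a quotient of a round cylinder. The tangent flows at points of $\mathcal S^0$ are not classified. To continue a flow through such a point, one would first need to know their geometry at infinity. That geometry is the subject of this paper.

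**Definition 1.1.** A *shrinker* is a complete connected four-dimensional space $(N,g,f)$ satisfying
$$\mathrm{Ric}+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f,$$
of one of the following kinds.

(a) $N$ is a smooth manifold.

(b) $N$ is the time $-1$ slice of a tangent flow of a closed Ricci flow, or of a noncollapsed limit of closed Ricci flows. By [B3], it is an orbifold with isolated singular points.

The potential $f$ is proper and grows quadratically, and $0\le R\le f$ [Ch, CZ, B3]. The critical points of $f$ are the points where $R=f$. Fang, Man and Zhang [FMZ] proved finite topological type when $R$ is bounded, and the conjecture that it holds for all complete shrinkers goes back to their work. Our first result proves this conjecture in dimension four.

**Theorem 1.2.** For every shrinker there are $\epsilon>0$ and a compact set outside which $N$ is smooth and
$$|\mathrm{Rm}|\le f^{1-\epsilon}.$$
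Consequently, the critical set of $f$ is compact, and $N$ is diffeomorphic to the interior of a compact manifold or orbifold with boundary. In particular, $N$ has finitely many ends and finitely many orbifold points.

To describe the ends, we add to $N$ a compact *link* $\mathcal L$. It is the unit sphere of the time-zero slice of the associated flow, defined in Section 2.3 by conjugate heat kernels as in [FL1]. A point of $\mathcal L$ is *singular* if its entropy at scale zero is negative. Such a point represents a singular ray of the time-zero slice.

**Theorem 1.3.** For each end $E$ of a shrinker, one of the following holds.

(i) $R\to3/2$ along $E$, and every pointed limit at infinity is of the form $S^3/\Gamma\times\mathbb R$.

(ii) $R\to1$ along $E$, and every pointed limit at infinity is a quotient of $S^2\times\mathbb R^2$.

(iii) The closure of $E$ contains only finitely many singular points of $\mathcal L$. The tangent flows at these points are quotients of $S^2\times\mathbb R^2$, and $f|\mathrm{Rm}|$ is bounded on $E$ outside any neighborhood of them.

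Both theorems apply to every tangent flow of a closed four-dimensional Ricci flow, including those at points of $\mathcal S^0$. Case (ii) occurs for the cylinder and for the Kähler shrinker of [BCCD]. Case (iii) with no singular points is the asymptotically conical case.

The closest earlier results are those of Munteanu and Wang [MW1, MW2], who studied the ends of four-dimensional shrinkers with bounded scalar curvature. For four-dimensional shrinking singularity models, Chow, Freedman, Shin and Zhang [CFSZ] proved quadratic curvature growth, which does not exclude critical points at infinity. Kähler shrinker surfaces were treated by Li and Wang [LW3]. For shrinking surfaces in $\mathbb R^3$, the counterpart of Theorem 1.3 is due to L. Wang [W].

We do not prove that the curvature is bounded, and we do not exclude the singular rays in (iii). We also do not settle the four-dimensional version of Perelman's diameter conjecture, whose three-dimensional case is proved in [FL2].

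### Some ingredients in the proofs

**Splitting at infinity.** Far out, the level sets of $f$ evolve approximately by three-dimensional Ricci flow, and a critical point of $f$ acts as a surgery. We show that blow-ups at infinity are products of a line with flat space or a $\kappa$-solution. Splitting at infinity was proved under curvature hypotheses by Naber [Na] and by Bertellotti and Buzano [BB]. The remaining difficulty is to show that surgeries do not accumulate. It resembles the question on singular times of three-dimensional flows raised in [Li].

**Analytic necks.** On a long region close to $S^2\times\mathbb R^2$, we extend the Ricci–DeTurck flow holomorphically in the $\mathbb R^2$ variables, on domains much larger than the parabolic scale. We use Angenent's parameter trick [An]. Cauchy estimates then reduce the flow to a perturbation of a linear ODE for the radius of the sphere.

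**The order of a singular point.** If the radius function vanishes to finite order, an iteration in the spirit of Simon's three-annulus lemma [Si] shows that it has a definite slope at nearby points. This bounds the curvature there. Such profiles are familiar from degenerate neckpinches [AIK]. If it vanishes to infinite order, we show that a region of fixed size collapses at once. This step combines the three-circle theorem with a Lyapunov–Perron iteration, stopped after finitely many steps as in Neishtadt's method [Ne].

### Organization of the paper

Section 2 recalls the heat kernel theory and defines the link. Section 3 classifies blow-ups at infinity. Section 4 constructs analytic necks. Sections 5 and 6 treat singular points of finite and infinite order. Section 7 proves the main theorems.

## 2. Preliminaries

We fix a noncompact shrinker. Constants $C,c>0$ may depend on it and may change from line to line.

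### 2.1 The associated flow

Let $\psi_t$, $t<0$, be the flow of $\nabla f/|t|$ with $\psi_{-1}=\mathrm{id}$. Then $g(t)=|t|\psi_t^*g$ is a Ricci flow. Under $\psi_t$, its worldlines correspond to gradient lines of $f$. The function $F=|t|\,f\circ\psi_t$ satisfies
$$\partial_tF=-|t|R,\quad |\nabla F|^2=F-t^2R,\quad \nabla^2F=\tfrac12g-|t|\mathrm{Ric},\quad \Box F=-2, \tag{2.1}$$
where $\Box=\partial_t-\Delta$. Self-similarity also gives
$$\langle\nabla F,\nabla(|t|R)\rangle=|t|\,\partial_t(|t|R). \tag{2.2}$$

### 2.2 Heat kernels and compactness

For a spacetime point $p$ at time $\mathfrak t(p)$, let $\nu_{p;t}$ be its conjugate heat kernel measure and $\mathcal N_p(\tau)$ its pointed Nash entropy. A *center* of $p$ at time $t\le\mathfrak t(p)$ is a point $y$ with
$$\int d_t^2(y,\cdot)\,d\nu_{p;t}\le H(\mathfrak t(p)-t),$$
where $H$ is Bamler's constant $H_4$. For a small fixed $\epsilon_1>0$, set
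$$\varrho(p)=\sup\{r\in(0,1]:\mathcal N_p(r^2)\ge-\epsilon_1\},\qquad \sup\emptyset=0.$$

The next two theorems are due to Bamler [B1, B2, B3] for closed flows and their noncollapsed limits (see also [FL1]). This covers Definition 1.1(b). Li and Wang [LW1, LW2] extended them to the flows in Definition 1.1(a).

**Theorem 2.1.**

(a) Centers exist, and $d_{W_1}(\nu_{p;t},\nu_{p';t})$ is nondecreasing in $t$. Moreover,
$$\nu_{p;t}\le C(\mathfrak t(p)-t)^{-2}dV_t,\qquad R(p)\ge\int R\,d\nu_{p;t}.$$
If $h$ is smooth and constant outside a compact set, then $\frac d{dt}\int h\,d\nu_{p;t}=\int\Box h\,d\nu_{p;t}$.

(b) The entropy $\mathcal N_p(\tau)\in[-C,0]$ is continuous and nonincreasing in $\tau$, and is continuous under $W_1$-convergence of the kernels. The flow is noncollapsed at all scales. Up to a constant factor, $\varrho(p)$ is the largest $r\le1$ such that the spatial $r$-ball about $p$ is smooth with $|\mathrm{Rm}|\le r^{-2}$.

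(c) If $B_t(x,r)$ is smooth with $|\mathrm{Rm}|\le r^{-2}$, then $|\mathrm{Rm}|\le(cr)^{-2}$ on $B_t(x,cr)$ at all negative times in $[t-c^2r^2,t+c^2r^2]$.

(d) For each $K$ there is $D$ with the following property. Let $y$ be a center of $p$ at time $t$, and let $t\le t'\le\mathfrak t(p)\le t+r^2$. Suppose $B_t(y,2Dr)\times[t,t']$ is smooth with $|\mathrm{Rm}|\le Kr^{-2}$. Then every center of $p$ at time $t'$ lies in $B_t(y,Dr)$.

Part (d) follows from [B1, Corollary 9.6], because a center at time $t'$ has its kernel at time $t$ within $W_1$-distance $2\sqrt H\,r$ of $y$. We refer to (d) as *tracking*.

**Theorem 2.2.** Given points $p_i$ and scales $\sigma_i$, a subsequence of the flows based at $p_i$ and rescaled by $\sigma_i^{-2}$ converges in the $\mathbb F$-sense. The limit is an ancient metric flow $\mathcal X=\mathcal R\sqcup\mathcal S$ over $(-\infty,0)$, with a base point at time $0$.

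(a) The convergence is smooth on $\mathcal R$, where the limit kernel is positive. Each $\mathcal R_t$ is connected and has completion $\mathcal X_t$. The parabolic Minkowski dimension of $\mathcal S$ is at most $2$.

(b) The Nash entropy passes to the limit. If it is constant, $\mathcal X$ is a shrinking soliton whose slices are singular in codimension at least four. In particular, this applies to tangent flows of $\mathcal X$ at its points, at its base point and at infinity. Tangent flows at points of $\mathcal S$ are not Euclidean.

(c) If $\mathcal R$ carries a function $v$ with $|\nabla v|=1$, $\nabla^2v=0$ and $\partial_tv=0$, then $\mathcal X$ splits off a line.

### 2.3 The link

**Lemma 2.3.** If $F(p)\le3/2$ and $\mathfrak t(p)-t$ is small, then every center $y$ of $p$ at time $t$ satisfies $|F(y,t)-F(p)|\le C\sqrt{\mathfrak t(p)-t}$.

*Proof.* Let $h=\chi(F)$, where $\chi$ is nondecreasing, is the identity on $[0,2]$, and is constant on $[3,\infty)$. By (2.1), $|\nabla h|+|\Box h|\le C$. Apply Theorem 2.1(a) and the definition of a center. ∎

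A *terminal point* $o$ is a family of measures $\nu_{o;t}$, $t<0$, obtained as the $W_1$-limit of $\nu_{p_i;t}$, where $\mathfrak t(p_i)\to0$ and $F(p_i)\to1$. We put $\mathfrak t(o)=0$ and $F(o)=1$. Centers, entropy and $\varrho$ are defined as before, and the results above extend to terminal points by approximation. The *link* $\mathcal L$ is the set of terminal points.

Identify $x\in N$, $f(x)\ge1$, with the spacetime point $(\psi_t^{-1}(x),t)$, $t=-1/f(x)$. At this point $F=1$, and the norm of the curvature equals $(f|\mathrm{Rm}|)(x)$. The space
$$\mathcal P=\{f\ge1\}\cup\mathcal L$$
is metrizable under convergence of times and kernels. It is compact by Lemma 2.3 and the properness of $f$.

A point $o\in\mathcal L$ is *singular* if $\lim_{\tau\to0}\mathcal N_o(\tau)<0$. If $p_i\to o$ and $\varrho(p_i)\to0$, then $o$ is singular.

## 3. Blow-ups at infinity

A *far blow-up* is a limit as in Theorem 2.2 for which
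$$F(p_i)\to1,\qquad\sigma_i\to0,\qquad|\mathfrak t(p_i)|/\sigma_i\to0. \tag{3.1}$$
By a diagonal argument, all tangent flows of a far blow-up are far blow-ups.

A $\kappa$-solution is a complete, nonflat, noncollapsed ancient flow with bounded nonnegative curvature. By [Br, BDS], a three-dimensional $\kappa$-solution is the Bryant soliton, or a quotient of the round sphere, the round cylinder or Perelman's solution on $S^3$.

**Proposition 3.1.** Every far blow-up is $\mathcal K\times\mathbb R$, where $\mathcal K$ is $\mathbb R^3$ or a $\kappa$-solution.

*Proof.* **Step 1: splitting.** On compact subsets of $\mathcal R$ we have, before rescaling, $|\mathrm{Rm}|\le C\sigma_i^{-2}$ and $|t|=o(\sigma_i)$. Also $F\to1$, by Lemma 2.3 and $|\nabla\sqrt F|\le\frac12$. By (2.1), the functions $\sigma_i^{-1}F$ subconverge, after subtracting constants, to a function as in Theorem 2.2(c). So $\mathcal X$ splits.

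If $\mathcal X$ is a soliton, its singular set is translation invariant and of codimension four, hence empty. By the classification of three-dimensional shrinkers [CCZ], $\mathcal X$ is then one of
$$\mathbb R^4,\qquad S^3/\Gamma\times\mathbb R,\qquad\text{a quotient of }S^2\times\mathbb R^2. \tag{3.2}$$
We take $\epsilon_1$ so small that the nonflat ones have entropy below $-\epsilon_1$.

**Step 2: nonnegative curvature.** Call a sequence $p_i$ *good* if (3.1) holds with $\sigma_i=\varrho(p_i)$. Suppose $R\varrho^2\to0$ along a good sequence. Theorem 2.1(a) gives $R\equiv0$ on the regular part of the limit. Its tangent flow at infinity is then $\mathbb R^4$, so its entropy vanishes identically. This contradicts $\mathcal N(1)=-\epsilon_1$. A diagonal argument now gives $\liminf R\varrho^2\ge c$ along all good sequences.

Let $\eta$ be the supremum, over good sequences, of the upper limit of $-k_1/R$, where $k_1$ is the least eigenvalue of the curvature operator. It is finite and is attained by a diagonal sequence. Along that sequence the rescaled flows converge smoothly on a backward parabolic neighborhood of $p_i$. The limit splits locally. It satisfies $k_1+\eta R\ge0$ near the base point, with equality there.

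Suppose $\eta>0$. Let $k_1\le k_2\le k_3$ be the eigenvalues of the three-dimensional factor, normalized to have sum $R$. Along Hamilton's ODE,
$$R\dot k_1-k_1\dot R=k_2^2(k_3-k_1)+k_3^2(k_2-k_1).$$
This is positive when $k_1<0<k_3$. Hence $\Box(k_1+\eta R)>0$ at the base point in the barrier sense, which is impossible at a backward minimum. Thus $\eta\le0$.

Every regular point of a far blow-up with nonzero curvature is the limit of a good sequence. Therefore $\mathrm{Rm}\ge0$ on $\mathcal R$. Moreover, where $R>0$, Shi's estimates give
$$|\nabla^k\mathrm{Rm}|\le C_kR^{1+k/2},\qquad|\nabla R^{-1/2}|+|\partial_tR^{-1}|\le C. \tag{3.3}$$
If $R$ vanishes somewhere, the entropy argument above shows that $\mathcal X=\mathbb R^4$. So assume $R>0$.

**Step 3: no singular points.** A bounded part of $\mathcal S$ is covered by $O(r^{-5/2})$ parabolic balls of radius $r$. Since $\mathcal S$ is translation invariant, its time projection is covered by $O(r^{-3/2})$ intervals of length $O(r^2)$. Hence almost every slice is a complete smooth manifold.

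Suppose $x\in\mathcal S_{t_0}$. Its tangent flows are nonflat members of (3.2), which have zero asymptotic volume ratio. So there are smooth slices $\mathcal X_t$, $t\nearrow t_0$, in which balls of radius at most $1$ about centers of $x$ have volume ratio tending to zero. These centers stay at bounded distance from the centers of the base point, by monotonicity of $d_{W_1}$. Balls of fixed radius about the latter have definite volume, by the kernel bound. This contradicts Bishop–Gromov comparison. Thus $\mathcal S=\emptyset$.

**Step 4: bounded curvature.** We follow [P, §11.7]. Suppose a slice of the three-dimensional factor has unbounded curvature. Point-picking, (3.3) and splitting at infinity give a blow-up limit $\Sigma^2\times\mathbb R$ with $R>0$.

If $\Sigma$ were noncompact, (3.3) would give infinitely many disjoint balls along a ray. By noncollapsing, each would carry a definite amount of total curvature, contrary to the Cohn-Vossen inequality. So $\Sigma$ is compact, and the slice contains arbitrarily thin necks going to infinity. This is impossible in nonnegative curvature, since the Sharafutdinov retraction does not increase the diameters of Busemann level sets. Thus each slice has bounded curvature.

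Worldlines extend forward to all negative times. Indeed, suppose one ended at time $b<0$. Since $\mathrm{Ric}\ge0$, it would stay at bounded distance from a worldline through $\mathcal X_b$, and hence in a compact product neighborhood.

By (3.3) and the curvature bounds on slices, the curvature along the worldlines issuing from any slice is uniformly bounded on compact time intervals. These worldlines therefore fill complete manifolds, which are the entire later slices. So the three-dimensional factor is an ordinary Ricci flow. By Hamilton's Harnack inequality it is a $\kappa$-solution. ∎

**Corollary 3.2.** Let $o\in\mathcal L$ be singular. Then either all its tangent flows are of the form $S^3/\Gamma\times\mathbb R$, or all are quotients of $S^2\times\mathbb R^2$.

*Proof.* The tangent flows have constant negative entropy, so they are nonflat members of (3.2). At centers of $o$, the possible limits of $|t|R$ are thus $3/2$ and $1$. By smooth convergence, the values at times $t$ and $t'\in[t,t/2]$ differ by $o(1)$. So only one limit occurs. ∎

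We call $o$ *round* in the first case and *cylindrical* in the second. A point $o\in\mathcal L$ is singular exactly when $\varrho(o)=0$, and the singular points form a closed set.

**Lemma 3.3.** For each $\sigma>0$ there is $\delta>0$ with the following property. Consider a far blow-up with $\varrho(p_i)/\sigma_i\to0$. Suppose that, at some point at time $-1$, the second smallest Ricci eigenvalue is at most $\delta R$. Then at time $-1$ we have $R\ge1-\sigma$ everywhere, and $R\le1+\sigma$ at the centers of the base point.

*Proof.* The base point has a nonflat tangent flow, so $\mathcal K$ becomes singular at time $0$. This excludes $\mathbb R^3$ and the Bryant soliton. The hypothesis excludes round spheres, and the conclusion is clear for cylinders.

For Perelman's solution and its quotients, small $\delta$ forces the time to be very early relative to the scale of the solution. As $t\to-\infty$, the flow near the centers approaches a cylinder or its quotient, so $|t|R\to1$ there. At minimum points of $R$, the rescaled limits are noncompact $\kappa$-solutions on which $R$ attains its minimum. They are therefore cylinders or their quotients. Hence $\frac d{dt}R_{\min}^{-1}\to-1$, and $|t|R_{\min}\to1$. ∎

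## 4. Analytic necks

### 4.1 The equation near the cylinder

Let $\tau$ satisfy $\partial_t\tau=-1$, and put $s=-\log\tau$. Write a metric on $S^2\times\mathbb R^2$ as
$$A_{ab}\,dz^adz^b+2\sqrt{2\tau}\,\beta_a\,dz^a+2\tau h,\qquad U=(A,\beta,h).$$
For each $z$, $U$ is a section of a fixed bundle over $S^2$. The shrinking cylinder is $\bar U=(I,0,g_{S^2})$. By scaling, the Ricci–DeTurck equation relative to its connection has the form
$$\partial_sU=\mathcal G(U,\sqrt\tau\,\partial_zU,\tau\partial_z^2U).$$
Here $\mathcal G$ is a fixed differential expression on $S^2$, analytic in $U$ and its derivatives.

Let $X$ be the space of complex $C^{2,1/2}$ sections over $S^2$. On an $s$-interval of length one, let $\mathbb E$ and $\mathbb H$ be the parabolic Hölder spaces of orders $5/2$ and $1/2$ over $S^2$. A subscript $l$ indicates the interval $[s_l,s_l+1]$, where $s_l=s_0+l$ and $\tau_l=e^{-s_l}$.

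The linearization $L$ of $\mathcal G(\cdot,0,0)$ at $\bar U$ acts on $A$, $\beta$ and $h$ by
$$\tfrac12\Delta,\qquad\tfrac12\Delta_{\rm Hodge}+\tfrac12,\qquad\tfrac12\Delta_{\rm Lichnerowicz}+1.$$
All three Laplacians are nonpositive. The eigenvalue $1$ has eigenvector $h=g_{S^2}$. The kernel consists of constant $A$ and of $h=(b\cdot\omega)g_{S^2}$, where $\omega\in S^2$. The rest of the spectrum lies in $(-\infty,-\frac12]$. Let $X_-$ be the corresponding subspace.

For small $m\in\mathbb C$ and $n=(a,b)\in\mathrm{Sym}^2\mathbb C^2\times\mathbb C^3$, set
$$U_{m,n}=\Big(I+a,\ 0,\ (1+m)\frac{1-b\cdot b}{(1+b\cdot\omega)^2}\,g_{S^2}\Big).$$
For real parameters these are round cylinders, pulled back by a linear map and a Möbius map. Their DeTurck vector field vanishes, since conformal maps of surfaces are harmonic. They therefore evolve by $\partial_sm=m$, $\partial_sn=0$.

Writing $U=U_{m,n}+\phi$ with $\phi\in X_-$ gives holomorphic coordinates $u=(m,n,\phi)$ near $\bar U$. We use the maximum of the three norms. The equation becomes
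$$\partial_su=(m,0,L\phi)+Q[u],\qquad Q[u]=Q(u,\sqrt\tau\,\partial_zu,\tau\partial_z^2u). \tag{4.1}$$
The map $Q$ is holomorphic from a ball in a product of copies of $\mathbb E$ into $\mathbb H$. It satisfies $D_uQ(0)=0$ and $Q((m,n,0),0,0)=0$. Hence
$$\|Q(u,v,w)\|\le C(\|u\|\|\phi\|+\|v\|+\|w\|). \tag{4.2}$$
On a ball of radius $\epsilon$, its Lipschitz constant is at most $C\epsilon$ in $u$ and at most $C$ in $(v,w)$.

The spectral gap and Schauder estimates show that a solution of $\partial_s\phi=L\phi+\psi$ in $X_-$ obeys
$$\|\phi\|_{\mathbb E_j}\le Ce^{-j/2}\|\phi(s_0)\|+C\sum_{l\le j}e^{-(j-l)/2}\|\psi\|_{\mathbb H_l}. \tag{4.3}$$
Fix $\epsilon_*>0$ small enough to absorb the constants of these linear estimates, here and in Section 6.

**Lemma 4.1.** Let $u$ solve (4.1). Suppose that, for each $l\le j$, it is holomorphic on the complex ball of radius $\sqrt{\tau_l}/\eta_l$ about $z$, where $\eta_l\le1$, with $\|u\|_{\mathbb E_l}\le\epsilon_*$. Then, at $z$,
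$$\|\phi\|_{\mathbb E_j}+\|Q[u]\|_{\mathbb H_j}\le C\max\Big\{e^{-j/4}\|\phi(s_0)\|,\ \max_{l\le j}e^{-(j-l)/4}\eta_l\Big\}.$$

*Proof.* Cauchy's estimates and (4.2) give $\|Q[u]\|_{\mathbb H_l}\le C\epsilon_*\|\phi\|_{\mathbb E_l}+C\eta_l$. Insert this into (4.3), and absorb the first term into $\max_{l\le j}e^{l/4}\|\phi\|_{\mathbb E_l}$. ∎

### 4.2 Holomorphic continuation

For a small $\vartheta>0$, fixed in Lemma 4.3, define a norm on $\mathbb C^2$ and its balls by
$$|z|_*=\min_{x\in\mathbb R^2}\big(|x|+|z-x|/\vartheta\big),\qquad\Omega_r=\{|z|_*<r\}.$$
We have $|z|\le|z|_*\le|z|/\vartheta$, and $|z|_*=|z|$ for real $z$.

**Definition 4.2.** An *analytic neck* at time $t$, of scale $\tau\le|t|$ and radius $\rho$, is a local diffeomorphism $\Psi$ from $S^2\times\{|z|<\rho\}$ into the smooth part of $N$ with the following property. The coordinates $u$ of $\Psi^*g(t)$ extend holomorphically to $\Omega_\rho$, with $\|u\|\le\epsilon_0$.

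We write
$$\Lambda=\rho/\sqrt\tau,\qquad q=\max\{\Lambda^{-1},\sup\|\phi\|\},\qquad\hat m(\zeta)=m(\rho\zeta).$$
The neck is *centered on* $p$ if $\tau=\mathfrak t(p)-t$ and $\Psi(S^2\times\{0\})$ contains a center of $p$.

The constant $\epsilon_0\le\epsilon_*/4$ is fixed in the next lemma. We do not require $\Psi$ to be injective. Paths lift until they reach the boundary, which is all that tracking needs.

At real points with $|z|\le\rho/2$, Cauchy's estimates give
$$\tau R=(1+m)^{-1}+O(q),\qquad\text{two eigenvalues of }\tau\mathrm{Ric}\text{ are }O(q). \tag{4.4}$$

**Lemma 4.3.** There are $\vartheta,\epsilon_0,K$ with the following property. An analytic neck with $\Lambda>K$ continues, on $|z|<\rho-K\sqrt\tau$ and for one unit of $s$-time, to charts in which the flow solves (4.1). The solution is holomorphic on $\Omega_{\rho-K\sqrt\tau}$, with $\|u\|_{\mathbb E}\le\epsilon_*$. Worldlines move by at most $\sqrt\tau$ in $z$.

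*Proof.* Rescale so that $\tau=1$.

**Step 1.** Given $\epsilon'>0$, we claim the following for small $\epsilon_0$ and large $K'$. On $|z|\le\Lambda-K'$, the flow $\Psi^*g(t')$ and its time derivative stay $\epsilon'$-close in $C^2$ to the shrinking cylinder and its time derivative.

Otherwise, take a contradicting sequence based at the offending points. The initial metrics converge to the cylinder in $C^{2,1/2}$. By Theorem 2.1(c) and Shi's estimates, the flows subconverge on a two-sided time interval to a complete flow of bounded curvature. By uniqueness [ChZ], this is the shrinking cylinder. Repeating the argument extends the convergence to the whole interval. Isometries between metrics bounded in $C^{2,1/2}$ are bounded in $C^{3,1/2}$. The convergence therefore holds in $C^2$ in the given coordinates, a contradiction.

**Step 2.** Extend this family to $S^2\times\mathbb R^2$ by cutting off its difference from the cylinder. Solve the harmonic map heat flow into the cylinder, starting from the identity. By Schauder theory and the implicit function theorem, the solution is close to the identity in the parabolic $C^{5/2}$ norm.

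The push-forward $U$ of the metric solves the DeTurck equation away from the cutoff, and it is close to $\bar U$ in $C^{3/2}$. Its initial data are close in $C^{2,1/2}$. Local Schauder estimates thus make $U-\bar U$ as small as we wish in $C^{5/2}$ on $|x|\le r+1$, where $r=\Lambda-K''$ and $K''$ is large. Cut it off again to obtain $\tilde U$ on $S^2\times\mathbb R^2$, equal to $U$ for $|x|\le r$.

**Step 3.** Choose a smooth $\chi\ge0$, with $|\nabla\chi|\le1$ and universally bounded higher derivatives, such that
$$r-3-|x|\le\chi(x)\le(r-1-|x|)_+.$$
For $\xi\in\mathbb C^2$ with $|\xi|<\vartheta$, let $\mathcal G_\xi$ be the DeTurck operator after the substitution $z=x+\chi(x)\xi$. On all of $S^2\times\mathbb R^2$, consider
$$\partial_sV=\mathcal G_\xi(\tilde U+V)-\mathcal G_0(\tilde U),\qquad V(s_0)=U(x+\chi(x)\xi,s_0)-U(x,s_0),$$
with $V(s_0)=0$ outside the support of $\chi$. The initial data depend holomorphically on $\xi$. By Cauchy's estimates they are $O(\epsilon_0)$ in $C^{2,1/2}$, provided $\vartheta K''\ge1$.

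We have $\mathcal G_\xi(\bar U)=0$. For a small universal $\vartheta$, the equation is therefore a small Lipschitz perturbation of the linearized equation on the cylinder, uniformly in $\Lambda$. The contraction principle gives a unique small solution $V_\xi\in C^{5/2}$, holomorphic in $\xi$.

For real $\xi$, the function $\tilde U(x+\chi(x)\xi,s)-\tilde U(x,s)$ is a small solution, so it equals $V_\xi$. Hence $U$ extends holomorphically to the complex ball of radius $\vartheta\chi(x)$ about each real $x$. These extensions agree on overlaps, because they agree at real points. The balls cover $\Omega_{r-3}$. The extension solves the equation by the identity theorem. ∎

**Lemma 4.4.** Let $o$ be cylindrical and let $\Lambda$ be fixed. For all $t$ close to $0$, there are analytic necks centered on $o$ with ratio $\Lambda$, such that $\sup\|u\|\to0$ as $t\to0$.

*Proof.* Near the centers, and on the time interval $[et,t]$, the flow approaches a quotient of the cylinder. Step 2 above gives real DeTurck solutions with $U-\bar U\to0$ on arbitrarily large regions.

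Repeat Step 3 with the substitution $z=x+(s-s_0)\chi(x)\xi$ and with zero initial data. This adds a first-order term whose coefficient is bounded in terms of $\Lambda$. The linear operator remains invertible, with a bound depending on $\Lambda$, so the contraction argument applies for late $t$. Finally, translate a center to $z=0$. ∎

We will also change a neck by translations, linear maps in $z$, Möbius maps, and a change of scale $\tau\to\tau'$. These act boundedly on $U$ and preserve the family $U_{m,n}$. For changes near the identity, at corresponding points,
$$1+m'=(1+m)\frac{\tau}{\tau'}+O(\|\phi\|),\qquad n'=\mathfrak a(n)+O(\|\phi\|),\qquad\|\phi'\|\le C\|\phi\|. \tag{4.5}$$
Here $\mathfrak a$ is holomorphic and $2$-Lipschitz. It is the identity if only the origin and the scale change. Given a small real $n_0=(a,b)$, we can arrange $\mathfrak a(n_0)=0$, using the linear map $(I+a)^{-1/2}$ and a Möbius map.

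## 5. Singular points of finite order

### 5.1 Profiles

Let $o$ be cylindrical. A *profile* of $o$ is a locally uniform limit $W$ on $\Omega_1$ of the functions $\hat m$, along necks centered on $o$ with $|n|\le\epsilon_0/2$ and $q,\tau\to0$. By (4.4), $W(0)=0$.

**Definition 5.1.** The *order* $d(o)\in\{1,2,\dots,\infty\}$ is the least vanishing order at $0$ of a profile of $o$.

For a real homogeneous polynomial $P$, let $\|P\|$ be the maximum of $|P|$ on the real unit ball. Fix $\alpha_d>0$ so that $\deg P=d$ and $\|P\|\le\alpha_d$ imply $|P|\le\epsilon_0/4$ on $\Omega_{16}$. Denote the homogeneous Taylor parts of $\hat m$ by $P_l$.

A neck has *type* $d$ if $|n|\le\epsilon_0/2$ and $|\hat m-P|\le c_d\alpha_d$ on $\Omega_1$, for some $P$ of degree $d$ with $\|P\|=\alpha_d$. We choose $c_d$ so small that this implies
$$|\hat m|\le\epsilon_0/3,\qquad\|P_d\|\ge\alpha_d/2,\qquad|\hat m(\zeta)|\ge2^{-d-1}\alpha_d\ \text{ for some real }|\zeta|=\tfrac12. \tag{5.1}$$
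When $d=1$, we can take $\hat m(\zeta)>0$ in the last assertion.

**Lemma 5.2.** Fix $d\ge1$ and $\alpha>0$. For every sufficiently small $\lambda>0$ there are $\sigma,C_\lambda>0$ with the following property. Consider a neck centered on $p$ with
$$|n|\le\epsilon_0/2,\qquad q\le\sigma,\qquad\|P_l\|\le\sigma\ \ (l<d),\qquad\|P_d\|\ge\alpha.$$
It continues on $\Omega_{7\lambda\rho}$ for an $s$-time $S$, where $e^{-S}/\lambda^d$ is bounded above and below in terms of $d$ and $\alpha$. At the final time there is a neck of type $d$, centered on $p$, with $\tau'=e^{-S}\tau$, $\rho'=\lambda\rho$ and
$$\sup|n'|\le\tfrac12\sup|n|+C_\lambda q,\qquad\sup\|\phi'\|\le\tfrac12\sup\|\phi\|+C_\lambda\Lambda^{-1}.$$
The coordinates are related by $z=B'z'+O(\sqrt\tau)$, with $|B'-I|\le1/10$.

*Proof.* Let $n(0)=(a,b)$ and $B=(I+a)^{-1/2}$. Define $S$ by $e^S\lambda^d\|P_d\circ B\|=\alpha_d$. Cauchy's estimates give the stated bounds on $S$. They also give, on $\Omega_8$,
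$$e^S\hat m(\lambda\zeta)=e^S\lambda^dP_d(\zeta)+O_{d,\alpha}(\lambda)+O_\lambda(\sigma). \tag{5.2}$$
Choosing first $\lambda$ and then $\sigma$ small, we get $e^S|m|\le\epsilon_0/2$ on $\Omega_{8\lambda\rho}$.

Apply Lemma 4.3 a total of $\lceil S\rceil$ times, reducing the radius by $\lambda\rho/\lceil S\rceil$ each time. Lemma 4.1 applies with $\eta_l=O_\lambda(\Lambda^{-1})$. It gives
$$m=e^{s-s_0}m(s_0)+O_\lambda(q),\qquad n=n(s_0)+O_\lambda(q),\qquad\|\phi\|=O_\lambda(q).$$
So the hypothesis of Lemma 4.3 holds at each stage. At the final time,
$$\|\phi\|\le Ce^{-S/4}\sup\|\phi(s_0)\|+O_\lambda(\Lambda^{-1}).$$

By tracking, a center of $p$ then lies at a point $z_0=O_\lambda(\sqrt\tau)$. Translate $z_0$ to the origin, and apply (4.5) with $n_0=n(z_0)$. The linear map is $B'=B+O_\lambda(q)$. The oscillation of $n(s_0)$ on $\Omega_{3\lambda\rho}$ is at most $C\lambda\sup|n|$. Since $S$ is large when $\lambda$ is small, the estimates for $n'$ and $\phi'$ follow. The new neck has type $d$ by (5.2). ∎

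**Proposition 5.3.** Suppose $d=d(o)<\infty$. For each sufficiently small $\lambda$, there are necks $\mathcal C_k$ of type $d$ centered on $o$, each obtained from the previous one by Lemma 5.2, such that $q_k\to0$ and $\sup|n_k|\to0$. Moreover, there is $\epsilon\in(0,1/6)$ with $\rho_k\le\tau_k^{3\epsilon}$ for large $k$.

*Proof.* By the minimality of $d$ and Montel's theorem, the parts $P_l$ with $l<d$ are uniformly small when $q$ and $\tau$ are small. Apply Lemma 5.2 to a sequence of necks whose profile has order $d$. This gives necks of type $d$ with $q,\tau\to0$. Now iterate the lemma with $\alpha=\alpha_d/2$.

We must check that $q$ stays small. One step increases it by at most a factor depending on $\lambda$. By (4.4) and (5.1), each new neck therefore has a point within distance $\rho$ of its center where $|\tau R-1|\ge c$. But $o$ is cylindrical, so $\tau R\to1$ on balls of radius $D\sqrt\tau$ about its centers, for every $D$. Thus $\Lambda$ stays as large as we wish if we start late enough, and it tends to infinity.

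The recursive estimates then keep $\phi$ small, and give $q_k\to0$ and $\sup|n_k|\to0$. Finally, $\rho_k=\lambda^k\rho_0$, and $\tau_{k+1}/\tau_k$ is bounded below. This gives $\epsilon$. ∎

### 5.2 Regularity near a point of finite order

**Proposition 5.4.** If $d(o)<\infty$, then $o$ has a neighborhood in $\mathcal P$ in which every $p\ne o$ satisfies
$$\varrho(p)>|\mathfrak t(p)|^{1-\epsilon}.$$
In particular, $o$ is an isolated singular point of $\mathcal L$.

*Proof.* Fix a small $\lambda$, and let $t_k=-\tau_k$ be the time of $\mathcal C_k$. Suppose $p_i\to o$, $p_i\ne o$ and $\varrho(p_i)\le|\mathfrak t(p_i)|^{1-\epsilon}$.

**Step 1: the centers leave the necks.** Suppose $p_i$ has a center in $\mathcal C_k$ with $|\zeta|<\lambda^2$. Track it through the next step.

If $\mathfrak t(p_i)\le t_{k+1}$, then $p_i$ lies in the continued chart. This gives $\varrho(p_i)\ge c|\mathfrak t(p_i)|^{1/2}$, which is impossible for large $i$. So $p_i$ has a center in $\mathcal C_{k+1}$ with $|\zeta|\le2\lambda$.

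If there were always a center with $|\zeta|<\lambda^2$, then $d_{W_1}(\nu_{p_i;t_k},\nu_{o;t_k})\to0$ as $k\to\infty$. By monotonicity this means $p_i=o$. So there is a first index $k=k_i$ with no such center. At that index there is a center at a point $\zeta_i$ with $\lambda^2\le|\zeta_i|\le2\lambda$. Since $p_i\to o$, we have $k_i\to\infty$. Pass to a subsequence so that $\zeta_i\to\zeta_*$ and $\hat m_{k_i}\to W$.

**Step 2: the profile has nonzero slope at $\zeta_*$.** Rescale $\mathcal C_k$ by $\rho_k^{-2}$. Since $n_k,\phi_k\to0$, the real charts collapse to a Euclidean disc.

By (2.1), the functions $(F-1)/\rho_k$ have gradient norm tending to $1$ and Hessian tending to $0$. Their limit is affine along limits of geodesics. It is thus a linear function $\varphi$, which vanishes at $0$ and $\zeta_*$ by Lemma 2.3. Gradient lines of $F$ converge to lines parallel to $\nabla\varphi$, and $|\nabla\varphi|=1$.

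By (2.2) and Shi's estimates, $\tau R$ changes by $O(\rho_k)$ along these lines in the chart. So (4.4) gives $W(\zeta)=w(\zeta\cdot e)$ for a unit vector $e\perp\nabla\varphi$, and $\zeta_*$ is a multiple of $e$.

The function $w$ vanishes to order $d$, with leading coefficient at least $\alpha_d/2$ in absolute value. It is bounded by $\epsilon_0$ on a fixed disc. For $\lambda$ small, $w'$ therefore has no zero with $0<|\xi|\le2\lambda$. Hence $\nabla W(\zeta_*)\ne0$.

Put $\sigma_i^2=\mathfrak t(p_i)-t_k$. We have $\sigma_i^2\ge\tau_k/2$. Otherwise Lemma 4.3 and tracking would again place $p_i$ in a chart. Lemma 3.3 and (4.4) now give $\sigma_i^2/\tau_k\to1+W(\zeta_*)$.

Translate $\mathcal C_k$ to $\zeta_i$, halve its radius, and change its scale to $\sigma_i^2$. By (4.5), we obtain necks centered on $p_i$ with
$$\hat m(\zeta)\to\frac{W(\zeta_*+\zeta/2)-W(\zeta_*)}{1+W(\zeta_*)}.$$
One application of Lemma 5.2 turns them into necks of type $1$, with $q\to0$. Their scale and radius are comparable to $\tau_k$ and $\rho_k$.

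**Step 3: following the slope.** We iterate Lemma 5.2 along $p_i$, with $d=1$, $\alpha=\alpha_1/2$ and a new parameter $\lambda'$. Each step multiplies $\rho$ by $\lambda'$, and multiplies $\tau$ by a number in $[\lambda'/C_1,C_1\lambda']$. Here $C_1$ is independent of $\lambda'$. Choose $\lambda'$ with
$$C_1\lambda'\le\tfrac14,\qquad(C_1\lambda')^{\epsilon/2}\le C_1^{-1}.$$
Then $\Lambda$ decreases by at least a factor $2$ and at most a fixed factor. The quantity $(\tau/\rho)\Lambda^{-\epsilon}$ does not decrease.

Initially, this quantity is at least $c\tau_k^{1-3\epsilon}\tau_k^{\epsilon/2}\ge\tau_k^{1-2\epsilon}$. So every neck in the iteration with $\Lambda\ge1$ has
$$\sqrt\tau=\Lambda\tau/\rho\ge\tau_k^{1-2\epsilon}.$$
On the other hand, $\max\{\varrho(p_i),|\mathfrak t(p_i)|\}\le\tau_k^{1-\epsilon}$. Any sequence of these scales, with $i\to\infty$, thus produces a far blow-up to which Lemma 3.3 applies.

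Let $\sigma\le\alpha_1/100$ be small enough for Lemma 5.2. By Lemma 3.3 and (4.4), there is $q_1>0$ such that, for large $i$, every neck in the iteration with $q\le q_1$ has $|m(0)|\le\sigma$. Choose $\Lambda_1$ so large that a step starting with $\Lambda\ge\Lambda_1$ preserves $q\le q_1$. The iteration then continues until $\Lambda<\Lambda_1$.

By (5.1) and (4.4), the last neck contains a point with $\tau R\le1-\alpha_1/8$, if $q_1$ is small. This point lies within distance $\Lambda_1\sqrt\tau$ of a center, so it survives in the far blow-up. This contradicts the lower bound in Lemma 3.3. ∎

## 6. Singular points of infinite order

We first record an estimate for holomorphic functions on $\Omega_1$.

**Lemma 6.1.** There are $c,\gamma>0$ with the following property. Suppose $W$ is holomorphic with $|W|\le1$ on $\Omega_1$, and $|W|\le e^{-A}$ on $\Omega_{e^{-\ell}}$. If $0<\theta<1$ and $\theta\ell<1$, then
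$$|W|\le\exp\Big(-\frac{c\,\theta^\gamma A}{1+\ell}\Big)\quad\text{on }\Omega_{1-\theta\ell}.$$

*Proof.* Put $b_0=\min\{1-e^{-\ell},1-\vartheta/2\}$. The three-circle theorem on complex lines through $0$ gives $|W|\le e^{-cA/(1+\ell)}$ on $\Omega_{1-b_0}$.

Suppose $|W|\le e^{-A'}$ on $\Omega_{1-b}$, where $b\le b_0$. Let $1-b\le|z|_*<1-(1-\vartheta/4)b$. Choose $z_0\in[0,z]$ with $|z_0|_*=1-b-\vartheta b/4$. The Euclidean balls about $z_0$ of radii $\vartheta^2b/4$ and $\vartheta b$ lie in $\Omega_{1-b}$ and $\Omega_1$, respectively. Also $|z-z_0|\le\vartheta b/2$. Hence
$$|W(z)|\le e^{-\mu A'},\qquad\mu=\frac{\log2}{\log(4/\vartheta)}.$$
Iterate until $b\le\theta b_0\le\theta\ell$. ∎

**Proposition 6.2.** If $d(o)=\infty$, there are $\rho_\infty>0$ and charts $\Psi_t$ on $S^2\times\{|z|<\rho_\infty\}$, for all $t$ close to $0$, with the following properties. The flow solves (4.1) with $\tau=|t|$. The solution is holomorphic on $\Omega_{\rho_\infty}$ and bounded by $\epsilon_*$, and $m,\phi\to0$ uniformly as $t\to0$. The point $o$ has centers at $z=O(\sqrt{|t|})$.

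*Proof.* **Step 1: a maximal continuation.** Fix a large $\Lambda_0$. By Lemma 4.4, choose a late neck centered on $o$, with ratio $\Lambda_0$ and $\|u\|\le\Lambda_0^{-1/2}$. Put
$$r_j=\rho_0\Lambda_0^{-1/2}e^{-j/4},\qquad\eta_j=\sqrt{\tau_j}/r_j=\Lambda_0^{-1/2}e^{-j/4}.$$
We construct necks at the times $s_j$, on nested domains $V_j=z_j+\Omega_{\rho_j}$, with no change of gauge.

Given the $j$-th neck, continue it by Lemma 4.3. Tracking gives a center at $z_{j+1}$, with $|z_{j+1}-z_j|\le C\sqrt{\tau_j}$. Let $\rho_{j+1}$ be the largest $\rho\le\rho_j-r_j$ such that $|m(\cdot,s_{j+1})|\le\epsilon_0$ on $z_{j+1}+\Omega_\rho$.

On $z_{j+1}+\Omega_{\rho_j-r_j}$, Lemma 4.1 applies with balls of radii $\vartheta r_l/2$, $l\le j$. It gives
$$\|\phi\|_{\mathbb E_j}+\|Q[u]\|_{\mathbb H_j}\le C\eta_j. \tag{6.1}$$
In particular, $|n|\le\epsilon_0/2$ and $m(s_{j+1})=e\,m(s_j)+O(\eta_j)$ there.

All profiles of $o$ vanish. So for each $\sigma>0$, we have $|m(s_j)|\le\sigma$ on $z_j+\Omega_{(1-\sigma)\rho_j}$ once $q_j$ and $\tau_j$ are small enough. For small $\sigma$, this gives $\rho_{j+1}\ge(1-\sigma)\rho_j-r_j$. By induction, $\rho_{j+1}\ge e^{-1/10}\rho_j$ and $q_j\le C\eta_j$. The construction thus continues indefinitely, and $\rho_{j+1}/\rho_j\to1$.

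Translate so that $z_j\to0$. Then $|z_j|\le r_j$. It remains to show that $\rho_j$ does not tend to zero.

**Step 2: two consequences of the ODE for $m$.** For $J>j$, integrating backward with (6.1) gives
$$|m(\cdot,s_j)|\le\epsilon_0e^{-(J-j)}+C\eta_j\quad\text{on }V_J. \tag{6.2}$$
Conversely, let $j$ be large, $j<j'\le1.1j$ and $r\le\rho_j$. Then
$$|m(\cdot,s_j)|\le\tfrac12\epsilon_0e^{-(j'-j)}\ \text{ on }\Omega_r\cap V_j\quad\Longrightarrow\quad\rho_{j'}\ge r-Cr_j. \tag{6.3}$$
Indeed, $Ce^{j'-j}\eta_j\le\epsilon_0/2$. So forward integration keeps $|m|\le\epsilon_0$ until time $s_{j'}$, on domains whose radius loses $r_l$ at step $l$. The maximality of $\rho_{l+1}$ gives (6.3) by induction.

**Step 3: the radius decays at most polynomially in $j$.** Starting from a large integer, set
$$\Delta_k=\lceil j_k/20\rceil,\qquad j_{k+1}=j_k+\Delta_k,\qquad a_k=\log(\rho_{j_k}/\rho_{j_{k+1}}).$$
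By Step 1, $a_k/\Delta_k\to0$.

Take $(j,j',J)=(j_k,j_{k+1},j_{k+2})$. Since $J-j\le j/5$, (6.2) gives $|m(s_j)|\le2\epsilon_0e^{-(J-j)}$ on the Euclidean ball of radius $\vartheta\rho_J/2$. Also $|m(s_j)|\le\epsilon_0$ on the ball of radius $\vartheta\rho_j/2$. The three-circle theorem verifies the hypothesis of (6.3) with
$$r=\tfrac\vartheta2\,\rho_j^{1-\mu}\rho_J^{\mu},\qquad\mu=\frac{j'-j+2}{J-j}.$$
Since $r_j=o(r)$, we get $a_k\le\mu(a_k+a_{k+1})+C$. This implies
$$\frac{a_k}{\Delta_k}\le\frac{a_{k+1}}{\Delta_{k+1}}+\frac C{\Delta_k}.$$
Sum from $k$ to infinity. Since $\Delta_k$ grows geometrically, we obtain $a_k\le C$. Hence $\rho_j\ge j^{-C}$ for large $j$.

**Step 4: a more accurate form of (6.2).** Let $j$ be large and $J>j$. Put $\delta=(J+1)r_j$, and assume $\delta\le\rho_J/2$. We construct a holomorphic function $W$ on $\Omega_{\rho_j-\delta}$ such that
$$|W-m(\cdot,s_j)|\le C\eta_j,\qquad\text{and}\qquad|W|\le Ce^{-(J-j)/2}\ \text{ on }\Omega_{\rho_J-\delta}. \tag{6.4}$$

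Start with $u^0=(0,n(\cdot,s_j),0)$. Define $u^{i+1}$ on $[s_j,s_J]$ by the linear problem
$$\partial_su^{i+1}=(m^{i+1},0,L\phi^{i+1})+Q[u^i],$$
$$(n^{i+1},\phi^{i+1})(s_j)=(n,\phi)(s_j),\qquad m^{i+1}(s_J)=0.$$
Here $z$ is only a parameter. We claim that, for $i\le J$, the iterate $u^i$ is holomorphic on $\Omega_{\rho_j-(i+1)r_j}$ and satisfies
$$\|m^i\|_{\mathbb E_l}+\|\phi^i\|_{\mathbb E_l}\le C_2\eta_l,\qquad\|n^i-n(s_j)\|_{\mathbb E_l}\le C_2\eta_j\qquad(j\le l<J).$$

Assume this for $i$. Then $\|u^i\|\le\epsilon_*$. On the next smaller domain, Cauchy's estimates and (4.2) give $\|Q[u^i]\|_{\mathbb H_l}\le C(\epsilon_*C_2+1)\eta_l$. Apply (4.3) to $\phi^{i+1}$, integrate forward for $n^{i+1}$, and integrate backward for $m^{i+1}$. This proves the claim for $i+1$, since $\epsilon_*$ is small and $C_2$ can be chosen large.

The true solution $u$ is defined on $V_J$ throughout $[s_j,s_J]$. Put
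$$D_i=\sup_{\Omega_{\rho_J-(i+1)r_j}}\ \max_{j\le l<J}\ e^{-(l-j)/2}\|u-u^i\|_{\mathbb E_l}.$$
The rate $1/2$ lies strictly between the eigenvalues $0$ and $1$. The linear solution operator is therefore bounded in this norm, uniformly in $J$.

The last two components of $u-u^{i+1}$ vanish at $s_j$. Its first component is at most $\epsilon_0$ at $s_J$. The Lipschitz bounds for $Q$ and Cauchy's estimates give
$$D_{i+1}\le C(\epsilon_*+\eta_j)D_i+Ce^{-(J-j)/2}\le\tfrac12D_i+Ce^{-(J-j)/2}.$$
Thus $D_J\le Ce^{-(J-j)/2}$. The function $W=m(\cdot,s_j)-m^J(\cdot,s_j)$ satisfies (6.4).

**Step 5: conclusion.** Fix a large integer $M$, and take $j=j_k$, $J=j_{k+M}$. By Step 3, $\delta\le e^{-j/5}\rho_J$ for large $k$. Moreover,
$$\ell:=\log\frac{\rho_j-\delta}{\rho_J-\delta}\le\sum_{i=k}^{k+M-1}a_i+Ce^{-j/5}\le CM.$$
Apply Lemma 6.1 to $W$, with $A=J/4$ and $\theta=M^{-2}$. Since $J/j\ge(21/20)^M$, we can choose $M$, independently of $k$, so that $|W|\le e^{-j}$ on $\Omega_r$, where
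$$r=(\rho_j-\delta)(1-\ell/M^2).$$
By (6.4), the hypothesis of (6.3) holds with $j'=j_{k+1}$. Therefore
$$a_k\le\frac2{M^2}\sum_{i=k}^{k+M-1}a_i+Ce^{-j_k/5}.$$

The number $\bar a_k=\sup_{i\ge k}a_i$ is finite by Step 3. It satisfies $\bar a_k\le\frac2M\bar a_k+Ce^{-j_k/5}$. Hence $\sum a_k<\infty$, and $\rho_\infty=\lim\rho_j>0$. Finally, (6.1) and (6.2), with $J\to\infty$, show that $m,\phi\to0$. ∎

**Corollary 6.3.** If $d(o)=\infty$, then $o$ has a neighborhood in $\mathcal P$ with the following properties. Each spacetime point $p$ in it lies in $\Psi_{\mathfrak t(p)}(S^2\times\{|z|\le\rho_\infty/2\})$, so that $\varrho(p)\ge c|\mathfrak t(p)|^{1/2}$. Each terminal point in it is cylindrical of infinite order.

*Proof.* Fix a late time $t$. If $p$ is close to $o$, it has a center at $z=O(\sqrt{|t|})$ at that time. Track it over unit intervals of $s$. The displacements are $O(\sqrt{\tau_j})$, so their sum is at most $\rho_\infty/4$. This proves the first assertion.

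If $p$ is terminal, then $|t|R\to1$ on balls of fixed radius about its centers. So $p$ is singular and cylindrical. It cannot have finite order, because the necks of Proposition 5.3 would contain points with $|\tau R-1|\ge c$ at distances tending to zero. ∎

## 7. Proofs of the main theorems

We first treat round points.

**Lemma 7.1.** Let $o$ be round. There is an end $E\cong\Sigma\times[0,\infty)$ of $N$ on which $\nabla f\ne0$ and all pointed limits at infinity are of the form $S^3/\Gamma\times\mathbb R$. Every $p\ne o$ in a neighborhood of $o$ in $\mathcal P$ lies in $E$, and satisfies $\varrho(p)\ge c|\mathfrak t(p)|^{1/2}$.

*Proof.* Let $x(t)\in N$ be the image under $\psi_t$ of a center of $o$. Then $|t|f(x(t))\to1$, and $N$ approaches $S^3/\Gamma\times\mathbb R$ near $x(t)$.

On these regions $|\nabla f|\to\infty$, while $\nabla^2f$ is bounded. So $\nabla f/|\nabla f|$ approaches the axial direction. The component $\Sigma(t)$ of the level set through $x(t)$ is thus a compact cross-section.

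By convergence of the rescaled flows, the worldlines through $\Sigma(t)$ stay near the centers during $[t,t/2]$. Hence the gradient lines issuing from $\Sigma(t)$ run through such cylindrical regions and cross $\Sigma(t/2)$. For a late time $t_0$, the regions between the hypersurfaces $\Sigma(2^{-k}t_0)$ form the required end $E$.

The curvature is bounded on $E$, so $|\mathrm{Rm}|\le C/|t|$ along its worldlines. If $p$ is close to $o$, then at some fixed late time its centers lie deep in $E$. Tracking on dyadic time intervals keeps them in $E$, and Lemma 2.3 keeps them far from $\partial E$. If $p$ is a spacetime point, the assertions follow. If $p$ is terminal, Lemma 2.3 places its centers within $C\sqrt{|t|}$ of those of $o$. Then $p=o$, by monotonicity of $d_{W_1}$. ∎

**Proof of Theorem 1.2.** The compact case is trivial. If the estimate fails, there are $x_i\to\infty$ that are orbifold points or satisfy $|\mathrm{Rm}|(x_i)\ge f(x_i)^{1-1/i}$. The corresponding points $p_i\in\mathcal P$ satisfy
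$$\varrho(p_i)\le C|\mathfrak t(p_i)|^{1-1/(2i)}.$$
A subsequence converges to a singular point $o\in\mathcal L$. This point is round, cylindrical of finite order, or cylindrical of infinite order. Lemma 7.1, Proposition 5.4 and Corollary 6.3 give a contradiction in the respective cases.

Consequently $|\nabla f|^2=f-R\ge f/2$ outside a compact set. Since $f$ is proper, its gradient flow identifies $\{f\ge a\}$ with $\{f=a\}\times[0,\infty)$ for large $a$. The remaining assertions follow. ∎

**Proof of Theorem 1.3.** Represent $E$ by a component of $\{f\ge a\}$, with $a$ large. Let $\mathcal L_E\subset\mathcal L$ be its set of limit points. It is the intersection of the closures of the connected sets $E\cap\{f\ge a'\}$, so it is compact and connected.

If $\mathcal L_E$ contains a round point, Lemma 7.1 gives (i).

The points of infinite order form an open subset of $\mathcal L$, by Corollary 6.3. This subset is also closed. Indeed, a limit of such points is singular, while round points and points of finite order are isolated among singular points. So if $\mathcal L_E$ contains one point of infinite order, it consists of such points. Every divergent sequence in $E$ then has a subsequence lying in the charts of Proposition 6.2. Along it, $R\to1$ and the pointed limits are covered by $S^2\times\mathbb R^2$. This is (ii).

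In the remaining case, all singular points of $\mathcal L_E$ are cylindrical of finite order. They form a compact discrete set, which is finite. If $x_i\in E$ and $(f|\mathrm{Rm}|)(x_i)\to\infty$, then $\varrho\to0$ at the corresponding points of $\mathcal P$. Every limit point of the sequence is thus one of these singular points. This is (iii). ∎
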